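\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,a4wide,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=magenta]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pol}{Pol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

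\begin{document}

\title[Orthogonality relations for Gross-Prasad periods]{Orthogonality relations for Gross-Prasad periods with application to central $L$-values of level one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove exact orthogonality relations for Gross-Prasad periods on definite orthogonal groups, in all ranks and weights. In trivial weight we show that these periods are Hecke equivariant modulo $2$. As an application, let $\Sigma$ be any level one orthogonal cuspidal representation of $\GL_{8k}$ over $\Q$ with regular integral infinitesimal character. We prove that every interlacing weight carries a level one symplectic isobaric representation $\Pi$ of $\GL_{8k}$ with $L(\frac12,\Pi\times\Sigma)\neq0$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Orthogonality relations}
The global Gan-Gross-Prasad conjecture \cite{GGP12} relates periods on $\SO_{m+1}\times\SO_m$ to central Rankin-Selberg $L$-values. That a non-zero period forces a non-zero central value was proved by Jiang and Zhang \cite{JZ20}, and by Yan \cite{Yan25} for generic representations of $\GSpin$ groups. To apply these theorems to a given form one has to find a second form with which it has a non-zero period. Existing methods in general rank do so by letting the level or the weight of the second form grow. The goal of this paper is to find it with level and weight both prescribed.

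Let $W$ be a positive definite quadratic space over $\Q$ of dimension at least $3$, and let $\LL$ be a genus of integral lattices in $W$. Put $V=W\oplus\Q e$ (an orthogonal sum), where $(e,e)=N$ is a positive integer. We assume:
\begin{equation}\label{eq-hyp}
\text{no $L\in\LL$ has an orthogonal direct summand isometric to $\Z e$.}
\end{equation}
This holds for any genus of even lattices with $N=1$, and for even unimodular lattices with $N=2$. Put
\[
G=\Or(V),\qquad H=\Or(W)\times\Or(\Q e).
\]
For a finite-dimensional unitary representation $U$ of $G(\R)$, let $M(H,U)$ be the space of $U$-valued algebraic modular forms for $H$ on the lattices $L\oplus\Z e$, $L\in\LL$. Let $M(G,U)$ be the corresponding space for $G$ on the genus of these lattices (see Section~\ref{section-preliminaries}). The Gross-Prasad period of $f\in M(G,U)$ and $g\in M(H,U)$ is
\begin{equation}\label{eq-period}
\PP(f,g)=\sum_{L\in \Or(W)(\Q)\backslash\LL}\frac{\big(f(L\oplus\Z e),\,g(L\oplus\Z e)\big)_U}{2\,|\Or(L)|}.
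\end{equation}

\begin{theorem}[Section~\ref{subsection-orthogonality}]\label{thm-orthogonality}
Assume \eqref{eq-hyp}. Let $\BB_G$ and $\BB_H$ be orthonormal bases of Hecke eigenforms in $M(G,U)$ and $M(H,U)$. Then
\begin{equation}\label{eq-orthogonality}
\sum_{f\in\BB_G}\overline{\PP(f,g)}\,\PP(f,g')=\delta_{g,g'}\qquad(g,g'\in\BB_H).
\end{equation}
Consequently there is an injection $g\mapsto f_g$ from $\BB_H$ to $\BB_G$ such that $\PP(f_g,g)\ne0$ for every $g$. If $\LL$ is the genus of $E_8$ and $N=2$, this injection is a bijection, for every $U$.
\end{theorem}

Under the Ichino-Ikeda conjecture \cite{II10}, the tempered terms of \eqref{eq-orthogonality} with $g=g'$ form a weighted first moment of central values. Exact averages of this kind are known in low rank, from the work of Michel and Ramakrishnan \cite{MR12}, Feigon and Whitehouse \cite{FW10}, and Martin \cite{Mar20}. Like several of those formulas, \eqref{eq-orthogonality} is Parseval's identity on a finite class set. The proof is elementary: condition \eqref{eq-hyp} removes all off-diagonal terms at once.

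\subsection{Application to central values}
Consider an isobaric representation $\tau_1\boxplus\cdots\boxplus\tau_r$ of $\GL_{2n}(\A)$, where $\A=\A_\Q$. We call it \emph{symplectic} (resp.\ \emph{orthogonal}) \emph{of level one} if the $\tau_i$ are distinct unitary cuspidal representations of symplectic (resp.\ orthogonal) type, unramified at every prime. It has \emph{weights} $w_1>\dots>w_n\ge0$ if its infinitesimal character is $\{\pm w_1,\dots,\pm w_n\}$.

\begin{theorem}[Section~\ref{subsection-proof-central}]\label{thm-central}
Let $k\ge1$ and $n=4k$.
\begin{enumerate}[(1)]
\item Let $v_1>\dots>v_n>0$ lie in $\frac12+\Z$. Let $\Sigma$ be a cuspidal representation of $\GL_{8k}(\A)$, orthogonal of level one, with integer weights $w_i$ satisfying
\begin{equation}\label{eq-interlacing}
v_1>w_1>v_2>w_2>\dots>v_n>w_n>0.
\end{equation}
Then there is an isobaric representation $\Pi$ of $\GL_{8k}(\A)$, symplectic of level one and with weights $v_1,\dots,v_n$, such that
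\[
L(\tfrac12,\Pi\times\Sigma)\neq0.
\]
For fixed $(v_i)$, the assignment $\Sigma\mapsto\Pi$ can be chosen injective.
\item Let $\Pi$ be a cuspidal representation of $\GL_{8k-2}(\A)$, symplectic of level one, with weights $v_1,\dots,v_{n-1}\in\frac12+\Z$. Let $w_1,\dots,w_n$ be integers with $w_1>v_1>\dots>v_{n-1}>w_n\ge0$. Then there is an isobaric representation $\Sigma$ of $\GL_{8k}(\A)$, orthogonal of level one, with $L(\frac12,\Pi\times\Sigma)\neq0$ and with integer weights $w'_i$ satisfying $\sum_i|w_i'-w_i|\le4$.
\end{enumerate}
\end{theorem}

The closest results in general rank that we know of are asymptotic. Nelson and Venkatesh \cite{NV21} average periods as an archimedean parameter tends to infinity. Wen \cite{Wen26} fixes a form on a definite group $\SO(V)$ and finds many non-zero central values on the stabilizers of rational lines of large complexity. Theorem~\ref{thm-central} produces fewer non-zero values, but it involves no large parameter and no ramified prime. The passage from periods to $L$-values uses the Rankin-Selberg argument of \cite{GJR04,JZ20,Yan25} and the endoscopic classification.

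\subsection{Application to congruences modulo $2$}
Now let $U$ be trivial, so that forms are functions on class sets. Fix embeddings of $\overline\Q$ into $\C$ and $\overline\Q_2$, and take eigenforms with real algebraic values. Write $f\equiv g$ if their eigenvalues for all Kneser neighbour operators $T_{p,j}$ at good primes $p$ agree modulo the maximal ideal of $\overline\Z_2$. We call $f$ on $G$ (resp.\ $g$ on $H$) \emph{primitive} if the numbers $f(\Lambda)$ (resp.\ $g(L\oplus\Z e)/|\Or(L)|$) lie in $\overline\Z_2$ and one of them is a unit. For primitive forms, $\PP^\flat(f,g):=2\PP(f,g)$ lies in $\overline\Z_2$.

\begin{theorem}[Section~\ref{subsection-proof-mod2}]\label{thm-mod2}
Assume \eqref{eq-hyp} and let $U$ be trivial.
\begin{enumerate}[(1)]
\item The injection in Theorem~\ref{thm-orthogonality} can be chosen so that $f_g\equiv g$ for all $g$.
\item If $f$ and $g$ are primitive eigenforms and $f\not\equiv g$, then $\PP^\flat(f,g)\in2\overline\Z_2$.
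\item Let $f\equiv g$ be primitive eigenforms. If every eigenform on $G$ congruent to $g$ is a multiple of $f$, then $\PP^\flat(f,g)$ is a unit.
\end{enumerate}
\end{theorem}

At level one, $f\equiv g$ means that the standard Satake polynomials agree modulo the maximal ideal at all odd primes. Part (1) then gives non-zero central values for congruent pairs (Corollary~\ref{cor-congruent}).

The idea that restriction to the fixed points of an automorphism of order $\ell$ respects Hecke operators modulo $\ell$ is due to Treumann and Venkatesh \cite{TV16}. We apply it to the reflection in $e$, for which the restriction map is the one defining the Gross-Prasad period.

\begin{remark}
These results fall short of the Gan-Gross-Prasad conjecture itself. We do not prove that a non-zero central value gives a non-zero period; see \cite{Yan26} for the pair $(\GSpin_{2n+1},\GSpin_2)$. Nor do we prove the refined formulas conjectured in \cite{II10,Emo20}.
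\end{remark}

\subsection{Organization of the paper}
Section~\ref{section-preliminaries} fixes notation. Section~\ref{section-orthogonality} proves Theorem~\ref{thm-orthogonality} and a variant in which $\Z e$ need not be a direct summand. Section~\ref{section-mod2} proves Theorem~\ref{thm-mod2}. Section~\ref{section-central} proves Theorem~\ref{thm-central}, and is the only place where the endoscopic classification is used.

\section{Preliminaries}\label{section-preliminaries}

\subsection{Algebraic modular forms}
We follow \cite{Gro99} and \cite[Chapter 4]{CL19}. Let $J$ be one of the groups $\Or(V)$, $\SO(V)$, $H$, $\SO(W)$, and let $\LL_J$ be the $J(\A_f)$-orbit of an integral lattice $\Lambda_0\subset V$. For a finite-dimensional unitary representation $U$ of $J(\R)$, put
\[
M(J,U)=\{f:\LL_J\to U\mid f(\gamma\Lambda)=\gamma f(\Lambda)\text{ for all }\gamma\in J(\Q)\}.
\]
This is a finite-dimensional space with inner product
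\[
\langle f,f'\rangle_J=\sum_{\Lambda\in J(\Q)\backslash\LL_J}\frac{(f(\Lambda),f'(\Lambda))_U}{|\operatorname{Stab}_{J(\Q)}\Lambda|}.
\]
The function $\phi_f(x)=x_\infty^{-1}f(x_f\Lambda_0)$ is a $U$-valued automorphic form on $J(\A)$. Every $\Z_p$-lattice has an automorphism of determinant $-1$, so an orthogonal group and its special orthogonal subgroup have the same adelic orbits.

Unless stated otherwise, $\Lambda_0=L_0\oplus\Z e$ with $L_0\in\LL$. Then $\LL_H=\{L\oplus\Z e:L\in\LL\}$, and we identify this set with $\LL$. Restriction from $\LL_G$ to $\LL_H$ is a linear map
\[
R:M(G,U)\to M(H,U),\qquad\text{and}\qquad \PP(f,g)=\langle Rf,g\rangle_H.
\]

A prime is \emph{good} if it does not divide $2\det\Lambda_0$. For a good prime $p$, a \emph{$(p,j)$-neighbour} of a lattice $\Lambda$ is a lattice $\Lambda'$ in its genus with $\Lambda/(\Lambda\cap\Lambda')\cong(\Z/p)^j$. Summing over $(p,j)$-neighbours in $V$ defines an operator $T^G_{p,j}$ on forms for $G$ or $\SO(V)$. Summing over those in $W$ defines $T^H_{p,j}$ on forms for $H$ or $\SO(W)$. On each space these operators commute and are self-adjoint. An \emph{eigenform} is a common eigenvector.

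\subsection{Gross-Prasad periods}
We write $[J]=J(\Q)\backslash J(\A)$.

\begin{lemma}\label{lemma-adelic}
Let $W=e^\perp\subset V$ and let $\Lambda_0\subset V$ be any integral lattice. Let $f\in M(\SO(V),U')$ and $g\in M(\SO(W),U)$, and let $A:U'\to U$ be $\SO(W)(\R)$-equivariant. Suppose that $\langle A\circ f|_{\LL_{\SO(W)}},g\rangle_{\SO(W)}\ne0$. Then the automorphic representations generated by the coordinates of $\phi_f$ and $\phi_g$ have irreducible summands $\pi$ and $\sigma$ such that
\begin{equation}\label{eq-GP}
\int_{[\SO(W)]}\phi(h)\overline{\phi'(h)}\,dh\neq0
\end{equation}
for some $\phi\in\pi$ and $\phi'\in\sigma$ fixed by the stabilizers of $\Lambda_0$ in the finite adelic groups. The same conclusion holds if $f\in M(G,U)$, $g\in M(H,U)$ and $\PP(f,g)\ne0$.
\end{lemma}

\begin{proof}
The inner product is a positive multiple of $\int_{[\SO(W)]}(A\phi_f(h),\phi_g(h))_U\,dh$. Expand the integrand in coordinates, and decompose each coordinate along finitely many irreducible summands. One of the resulting integrals is non-zero. For the last assertion, $\SO(W)(\Q)$ has index $4$ in $H(\Q)$, so $\langle Rf,g\rangle_{\SO(W)}=4\PP(f,g)$.
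\end{proof}

\subsection{Groups of level one}
Let $\SO_{8k-1}$, $\SO_{8k}$ and $\SO_{8k+1}$ be the special orthogonal groups of the lattices
\[
E_7\oplus E_8^{k-1},\qquad E_8^k,\qquad E_8^k\oplus A_1.
\]
They are split at every prime, and the stabilizers of these lattices are hyperspecial at every prime, including $2$ \cite[Chapter 2 and Appendix B]{CL19}. An automorphic representation has \emph{level one} if it has a non-zero vector fixed by these stabilizers.

\section{The orthogonality relations}\label{section-orthogonality}

\subsection{Proof of Theorem~\ref{thm-orthogonality}}\label{subsection-orthogonality}
The following lemma is a special case of the Eichler-Kneser theorem on unique decomposition of definite lattices \cite[105:1]{OM63}.

\begin{lemma}\label{lemma-cancellation}
Assume \eqref{eq-hyp}. If $\gamma\in G(\Q)$ maps a lattice of $\LL_H$ to a lattice of $\LL_H$, then $\gamma\in H(\Q)$.
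\end{lemma}

\begin{proof}
Suppose that $\gamma(L\oplus\Z e)=L'\oplus\Z e$, and write $\gamma e=x+ae$ with $x\in L'$ and $a\in\Z$. Then $N=(x,x)+a^2N$, so either $\gamma e=\pm e$ or $a=0$. In the second case $\Z x=\gamma(\Z e)$ is an orthogonal summand of $L'\oplus\Z e$ contained in $L'$. It is then an orthogonal summand of $L'$, contrary to \eqref{eq-hyp}.
\end{proof}

For $g\in M(H,U)$, define $Ig:\LL_G\to U$ by
\[
Ig(\gamma\Lambda)=\gamma g(\Lambda)\quad(\gamma\in G(\Q),\ \Lambda\in\LL_H),
\]
and by zero outside $G(\Q)\LL_H$. This is well defined by Lemma~\ref{lemma-cancellation}. It lies in $M(G,U)$, and $RIg=g$.

The lemma also shows that $H(\Q)\backslash\LL_H\to G(\Q)\backslash\LL_G$ is injective, and that a lattice of $\LL_H$ has the same stabilizer in $G(\Q)$ as in $H(\Q)$. Therefore
\[
\langle f,Ig\rangle_G=\langle Rf,g\rangle_H=\PP(f,g).
\]
Parseval's identity now gives
\[
\sum_{f\in\BB_G}\overline{\PP(f,g)}\,\PP(f,g')=\langle Ig,Ig'\rangle_G=\langle RIg,g'\rangle_H=\delta_{g,g'}.
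\]
Thus the matrix $(\PP(f,g))$ has rank $|\BB_H|$. Choose a non-zero minor of that size, and a non-zero term in its Leibniz expansion. This term defines the injection $g\mapsto f_g$.

Finally, the genus of $E_8\oplus A_1$ consists of one class \cite[\S2.3]{CL19}. In that case $R$ is also injective, so $|\BB_G|=|\BB_H|$. \qed

\subsection{Arbitrary vectors}
The lattice $E_8^k$ has no summand $A_1$, so the pair $\SO_{8k-1}\subset\SO_{8k}$ needs a different argument. We remove the off-diagonal terms with an annihilator polynomial, as in the theory of spherical codes \cite{DGS77}. Let $\Pol_d$ be the space of complex polynomial functions of degree at most $d$ on $V\otimes\R$.

\begin{proposition}\label{prop-vector}
Let $\Lambda_0\subset V$ be any integral lattice, let $e\in\Lambda_0$ have $(e,e)=N>0$, and put $W=e^\perp$. Let $U$ be a finite-dimensional representation of $\SO(V)(\R)$, and let $A:U\otimes\Pol_{2N}\to U$ be evaluation at $e$. Then the map
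\[
M(\SO(V),U\otimes\Pol_{2N})\to M(\SO(W),U),\qquad f\mapsto A\circ f|_{\LL_{\SO(W)}},
\]
is surjective.
\end{proposition}

\begin{proof}
Define an $\SO(W)(\R)$-invariant element of $\Pol_{2N}$ by
\[
Q(x)=\prod_{j=-N}^{N-1}\frac{(x,e)-j}{N-j}.
\]
For $g\in M(\SO(W),U)$ put
\[
f(\Lambda)=\sum_{\substack{\gamma\in\SO(W)(\Q)\backslash\SO(V)(\Q)\\ \gamma\Lambda\in\LL_{\SO(W)}}}\gamma^{-1}\big(g(\gamma\Lambda)\otimes Q\big).
\]
Each term depends only on the coset of $\gamma$. Every lattice of $\LL_{\SO(W)}$ contains $e$, so $\gamma\mapsto\gamma^{-1}e$ embeds the index set into the vectors of norm $N$ in $\Lambda$. Hence the sum is finite, and $f\in M(\SO(V),U\otimes\Pol_{2N})$.

Let $\Lambda\in\LL_{\SO(W)}$. The map $A$ sends the term indexed by $\gamma$ to $Q(\gamma e)\,\gamma^{-1}g(\gamma\Lambda)$. The number $(\gamma e,e)=(e,\gamma^{-1}e)$ is an integer in $[-N,N]$, and it equals $N$ only if $\gamma e=e$. So $Q(\gamma e)$ is $1$ on the trivial coset and $0$ on the others. Thus $Af(\Lambda)=g(\Lambda)$.
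\end{proof}

\section{Reduction modulo $2$}\label{section-mod2}

In this section $U$ is trivial and \eqref{eq-hyp} holds. Choose a finite extension $K/\Q_2$ containing the values of the eigenforms under consideration and a square root of every odd prime. This is possible because $\Q_2$ has finitely many quadratic extensions. Let $\OO$ be its ring of integers and $\varpi$ a uniformizer. Let $M_G$ and $M_H$ be the modules of $\OO$-valued functions on the two class sets. By Lemma~\ref{lemma-cancellation}, $R:M_G\to M_H$ is surjective.

\subsection{Hecke equivariance}

\begin{proposition}\label{prop-equivariance}
For every good prime $p$ and every $j$, the map $RT^G_{p,j}-T^H_{p,j}R$ takes $M_G$ into $2M_H$.
\end{proposition}

\begin{proof}
Let $\Lambda=L\oplus\Z e$ and let $r$ be the reflection in $e$. It fixes $\Lambda$ and so permutes the $(p,j)$-neighbours of $\Lambda$. For $f\in M_G$ we have $f(r\Lambda')=f(\Lambda')$. Hence the neighbours not fixed by $r$ contribute an element of $2\OO$ to $T^G_{p,j}f(\Lambda)$.

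Suppose that $r\Lambda'=\Lambda'$. Since $p$ is odd, the self-dual lattice $\Lambda'_p$ is the orthogonal sum of its intersections with $W_p$ and $\Q_pe$, and both are self-dual. The only self-dual lattice in $\Q_pe$ is $\Z_pe$. At all other primes $\Lambda'$ agrees with $\Lambda$. Therefore $\Lambda'=L'\oplus\Z e$, where $L'_p$ is self-dual and $L'$ agrees with $L$ away from $p$. Self-dual lattices in $W_p$ form one $\Or(W_p)$-orbit, so $L'$ is a $(p,j)$-neighbour of $L$. Conversely, each such $L'$ gives a neighbour fixed by $r$. The fixed neighbours therefore contribute exactly $T^H_{p,j}Rf(L)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-mod2}}\label{subsection-proof-mod2}
Let $\mathbb T$ be the $\OO$-algebra of endomorphisms of $M_G\oplus M_H$ generated by the pairs $(T^G_{p,j},T^H_{p,j})$. By Proposition~\ref{prop-equivariance}, $Rt\equiv tR\pmod2$ for all $t\in\mathbb T$. The algebra $\mathbb T$ is commutative and finite over $\OO$, so it is the product of its localizations at its maximal ideals $\mm$. Let $1_\mm$ be the corresponding idempotents. Each eigenform is fixed by exactly one $1_\mm$, and $f\equiv g$ if and only if $f$ and $g$ belong to the same $\mm$.

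We claim that
\begin{equation}\label{eq-block}
1_\mm R:1_\mm M_G\to1_\mm M_H
\end{equation}
is surjective. Given $y\in1_\mm M_H$, choose $x\in M_G$ with $Rx=y$. Then $1_\mm R1_\mm x\equiv1_\mm Rx=y\pmod2$, and the claim follows from Nakayama's lemma.

Over $K$, the matrix of \eqref{eq-block} in the bases of eigenforms is $(\PP(f,g))$, where $f\in\BB_G$ and $g\in\BB_H$ belong to $\mm$. Its rank is the number of such $g$. Choosing a non-zero term of a non-zero maximal minor for each $\mm$ proves (1).

Now let $f$ and $g$ be primitive eigenforms. The functional
\[
\ell_g(y)=\sum_{L\in\Or(W)(\Q)\backslash\LL}\frac{y(L)g(L)}{|\Or(L)|}
\]
maps $M_H$ onto $\OO$, and $\PP^\flat(f,g)=\ell_g(Rf)$. Write $t(f)$ and $t(g)$ for the eigenvalues of $t\in\mathbb T$. Self-adjointness gives $\ell_g(ty)=t(g)\ell_g(y)$, so
\[
(t(f)-t(g))\,\PP^\flat(f,g)=\ell_g\big((Rt-tR)f\big)\in2\OO.
\]
If $f\not\equiv g$, then $t(f)-t(g)$ is a unit for some $t$. This proves (2).

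In the situation of (3), $f$ generates $1_\mm M_G$. Since \eqref{eq-block} is surjective, $1_\mm Rf$ generates $1_\mm M_H$. As $\ell_g=\ell_g\circ1_\mm$ maps onto $\OO$, the value $\ell_g(Rf)$ is a unit. \qed

\subsection{Satake parameters}
Let $f$ be an eigenform of trivial weight on one of the level one genera, and let $n$ be the rank of the group. For an odd prime $p$, let $\{x_1^{\pm1},\dots,x_n^{\pm1}\}$ be its standard Satake parameter, and put
\[
P_p(f,X)=\prod_{i=1}^n(1-x_iX)(1-x_i^{-1}X).
\]

\begin{lemma}\label{lemma-satake}
Let $t_{p,j}$ be the eigenvalue of $T_{p,j}$ on $f$, with $t_{p,0}=1$. Then $P_p(f,X)\in\OO[X]$, and
\[
P_p(f,X)\equiv\sum_{j=0}^nt_{p,j}X^j(1+X^2)^{n-j}\pmod\varpi.
\]
\end{lemma}

\begin{proof}
Write $\Lambda_p$ as an orthogonal sum of $n$ hyperbolic planes and at most one line. Let $T$ be the associated split torus and $TN_0$ a Borel subgroup. The Satake transform of $T_{p,j}$ is $\sum_{\nu\in\Z^n}a_\nu x^\nu$. Here $a_\nu$ is an integral power of $p^{1/2}$ times the size of the set $Y_\nu$ of $(p,j)$-neighbours in $N_0(\Q_p)\nu(p)\Lambda_p$.

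A neighbour lies between $p\Lambda_p$ and $p^{-1}\Lambda_p$, so $a_\nu=0$ unless $\nu\in\{0,\pm1\}^n$. The transform is invariant under signed permutations. It therefore equals $\sum_{i=0}^nc_{ji}s_i$, where $s_i$ is the $i$-th elementary symmetric function of $x_1+x_1^{-1},\dots,x_n+x_n^{-1}$.

The $2$-group $\{\pm1\}^n\subset T(\Z_p)$ acts on $Y_\nu$. A self-dual lattice fixed by this group is the sum of its intersections with the planes and the line. It is therefore of the form $\nu'(p)\Lambda_p$, and it can lie in $Y_\nu$ only if $\nu'=\nu$. So $|Y_\nu|$ is odd precisely when $\nu(p)\Lambda_p$ is a $(p,j)$-neighbour, that is, when $\nu\in\{0,\pm1\}^n$ has $j$ non-zero entries.

Since $p^{1/2}\equiv1\pmod\varpi$, the matrix $(c_{ji})$ is congruent to the identity and is invertible over $\OO$. Thus $s_j\in\OO$ and $s_j\equiv t_{p,j}$. The lemma follows from $P_p(f,X)=\sum_j(-1)^js_jX^j(1+X^2)^{n-j}$.
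\end{proof}

\section{Application to central values}\label{section-central}

\subsection{Arthur parameters of level one}
We use the following consequences of the classification of Arthur \cite{Art13}, as extended to these inner forms by Ta\"ibi \cite{Tai19}. See \cite[Chapters 6 and 8]{CL19} for the formulation at level one.

\begin{theorem}\label{thm-arthur}
Let $d\in\{8k-1,8k,8k+1\}$ and $m=\lfloor d/2\rfloor$.
\begin{enumerate}[(i)]
\item An irreducible level one automorphic representation $\pi$ of $\SO_d$ has a parameter $\psi(\pi)=\boxplus_i\tau_i[b_i]$. The $\tau_i$ are self-dual unitary cuspidal representations of $\GL_{a_i}(\A)$ of level one, the pairs $(\tau_i,b_i)$ are distinct, and $\sum a_ib_i=2m$. The standard Satake parameters and the infinitesimal character of $\pi$ are those of $\boxplus_i\boxplus_{j=0}^{b_i-1}\tau_i|\cdot|^{(b_i-1)/2-j}$.
\item If all $b_i=1$, then $\psi(\pi)$ is symplectic for odd $d$ and orthogonal for even $d$.
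\item Let $\tau$ be a cuspidal representation of $\GL_{2m}(\A)$ of level one with distinct positive weights. Assume that $\tau$ is symplectic with weights in $\frac12+\Z$ if $d$ is odd, and orthogonal with weights in $\Z$ if $d$ is even. Then $\tau=\psi(\pi)$ for some $\pi$ as in (i).
\item For odd $d$, level one automorphic representations occur with multiplicity one.
\end{enumerate}
\end{theorem}

If $\pi_\infty$ has highest weight $\lambda$, the weights of $\psi(\pi)$ are $|\lambda_i|+d/2-i$. By the proof of Lemma~\ref{lemma-satake}, the eigenvalues of the $T_{p,j}$ determine the standard Satake parameter at $p$, in any weight. By \cite{JS81}, all irreducible representations arising from one eigenform $f$ therefore have the same parameter. We denote it by $\psi(f)$.

\subsection{The Rankin-Selberg integral}
Let $V=W\oplus\Q e$, where $(\SO(V),\SO(W))$ is $(\SO_{8k+1},\SO_{8k})$ or $(\SO_{8k},\SO_{8k-1})$. Let $\pi$ and $\sigma$ be irreducible automorphic representations of these groups such that \eqref{eq-GP} holds for some vectors of level one. Let $\tau$ be a unitary cuspidal representation of $\GL_a(\A)$ of level one.

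Let $G_a$ be the special orthogonal group of the sum of $W$ and $a$ hyperbolic planes, and let $P\subset G_a$ be a parabolic subgroup with Levi factor $\GL_a\times\SO(W)$. Let $N_{a-1}$ be the unipotent radical of a parabolic subgroup stabilizing an isotropic flag of dimensions $1,\dots,a-1$. Choose a Bessel character $\chi$ of $N_{a-1}(\A)$ whose Bessel subgroup is $B=\SO(V)\ltimes N_{a-1}$. Put $\rho=\wedge^2$ if $\dim W$ is even and $\rho=\operatorname{Sym}^2$ if it is odd.

Let $\sigma'$ be $\overline\sigma$, conjugated by an element of $\Or(W)(\Q)$ if the unfolding requires it. This does not change its parameter. For a holomorphic section $\xi_s$ of $\Ind_{P(\A)}^{G_a(\A)}(\tau|\cdot|^s\otimes\sigma')$ with Eisenstein series $E(\cdot,\xi_s)$, and for $\phi\in\pi$, put
\[
Z(s)=\int_{[\SO(V)]}\int_{[N_{a-1}]}E(ux,\xi_s)\chi(u)^{-1}\phi(x)\,du\,dx.
\]
We recall its evaluation from \cite{GPSR97} and \cite[\S4]{JZ20}; compare \cite[Theorem 1.1]{Yan25}. Our groups are split at all primes, so the unramified computation needed is that of \cite{Sou17}.

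For factorizable data, a sufficiently large finite set of places $S\ni\infty$, and $\Re(s)\gg0$,
\begin{equation}\label{eq-RS}
Z(s)=\frac{L^S(s+\frac12,\pi\times\tau)}{L^S(s+1,\sigma\times\tau)\,L^S(2s+1,\tau,\rho)}\prod_{v\in S}Z_v(s),
\end{equation}
where
\[
Z_v(s)=\int_{B'(\Q_v)\backslash B(\Q_v)}\mathfrak b_v\big(\pi_v(y)\phi_v,\ \xi_{s,v}(\epsilon y)\big)\chi_v(y)^{-1}\,dy.
\]
Here $\pi_v$ and $\chi_v$ are extended trivially to $B(\Q_v)$, and $\epsilon\in G_a(\Q)$. The stabilizer of $P\epsilon$ in $B$ is $B'=\SO(W)\ltimes N'$, where $N'$ is isomorphic to a maximal unipotent subgroup of $\GL_a$. The non-zero pairing $\mathfrak b_v$ is the product of a Whittaker functional of $\tau_v$ and the local component of the period \eqref{eq-GP}.

\begin{lemma}\label{lemma-local}
For each $v\in S$, the data can be chosen so that $Z_v(s)$ is a non-zero constant.
\end{lemma}

\begin{proof}
We have $\dim N_{a-1}=(a-1)(\dim W+a)$, so
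\[
\dim B'\backslash B=a\dim W+\tfrac12a(a-1)=\dim P\backslash G_a.
\]
Hence the $B(\Q_v)$-orbit of $P\epsilon$ is open. Let $Y\subset B(\Q_v)$ be a small submanifold through $1$ complementary to $B'(\Q_v)$. Then $(p,y)\mapsto p\epsilon y$ is an open embedding of $P(\Q_v)\times Y$.

Choose $\phi_v$ and $z\in\tau_v\otimes\sigma'_v$ with $\mathfrak b_v(\phi_v,z)=1$. For $\eta\in C_c^\infty(Y)$ there is a smooth holomorphic section supported in $P(\Q_v)\epsilon Y$ with $\xi_{s,v}(\epsilon y)=\eta(y)z$. For this section $Z_v(s)$ is independent of $s$. It is non-zero if $\eta\ge0$, $\eta(1)>0$ and the support of $\eta$ is small enough.
\end{proof}

\begin{lemma}\label{lemma-poles}
Assume that $\psi(\sigma)=\Theta$ is cuspidal. If $Z(s)$ has a pole at a real point $s_0\ge\frac12$, then so does the product of finite $L$-functions $L^\infty(s,\tau\times\Theta)L^\infty(2s,\tau,\rho)$.
\end{lemma}

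\begin{proof}
The domain of integration of $Z(s)$ is compact, so the Eisenstein series has a pole at $s_0$. By \cite{Lap08} this already happens for a section that is finite under a maximal compact subgroup. The inducing datum is cuspidal, since $\SO(W)$ is anisotropic. Hence the global intertwining operator has a pole at $s_0$ \cite[IV.1]{MW95}.

After enlarging $S$, this operator is
\[
\frac{L^S(s,\tau\times\Theta)\,L^S(2s,\tau,\rho)}{L^S(s+1,\tau\times\Theta)\,L^S(2s+1,\tau,\rho)}\prod_{v\in S}\mathcal M_v(s).
\]
The denominator is an absolutely convergent Euler product near $s_0$, by \cite{JS81,LRS99}. The integral defining $\mathcal M_\infty(s)$ converges near $s_0$, because $\sigma'_\infty$ is a representation of a compact group and the exponents of $\tau_\infty$ have absolute value less than $\frac12$.

At a prime $p\in S$, embed $\tau_p\otimes\sigma'_p$ in an unramified principal series and factor $\mathcal M_p(s)$ into rank one operators. Each of them becomes entire after division by its Tate $L$-factor. The product of these factors is $L(s,\tau_p\times\Theta_p)L(2s,\tau_p,\rho)$. So the global operator is $L^\infty(s,\tau\times\Theta)L^\infty(2s,\tau,\rho)$ times an operator holomorphic at $s_0$.
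\end{proof}

The next proposition follows the method of \cite[Theorem 5.7]{JZ20}. We give the proof because the form supplied by Theorem~\ref{thm-orthogonality} is not known in advance to have a generic parameter.

\begin{proposition}\label{prop-period-L}
Let $\pi$ and $\sigma$ be as above, and assume that $\psi(\sigma)=\Theta$ is cuspidal. Then all $b_i=1$ in $\psi(\pi)=\boxplus_i\tau_i[b_i]$, and $L(\frac12,\psi(\pi)\times\Theta)\ne0$.
\end{proposition}

\begin{proof}
Let $b=\max_ib_i$, and let $\tau$ be any $\tau_i$ with $b_i=b$. We have
\[
L^S(s+\tfrac12,\pi\times\tau)=\prod_i\prod_{j=0}^{b_i-1}L^S(s+\tfrac{b_i}2-j,\tau_i\times\tau).
\]
At $s=b/2$ every argument on the right is at least $1$, so no factor vanishes \cite{JS81,Sha81}. The factor $L^S(s+1-\frac b2,\tau\times\tau)$ has a pole there. The denominator in \eqref{eq-RS} is holomorphic at $b/2$. By Lemma~\ref{lemma-local}, $Z(s)$ has a pole at $b/2$ for suitable data. By Lemma~\ref{lemma-poles},
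\begin{equation}\label{eq-pole}
L^\infty(s,\tau\times\Theta)\,L^\infty(2s,\tau,\rho)\quad\text{has a pole at }s=b/2.
\end{equation}

Suppose that $b\ge2$. The second factor in \eqref{eq-pole} converges absolutely at $b/2$, so the first has a pole. This forces $b=2$ and $\tau\cong\Theta$. But $\Theta$ has degree at least $8k-2$ and $\psi(\pi)$ has degree $8k<2(8k-2)$, a contradiction.

Hence $b=1$, and \eqref{eq-pole} holds at $s=\frac12$ for every $\tau=\tau_i$. The function $L^\infty(s,\tau\times\tau)$ has a simple pole at $1$. Neither its symmetric square factor nor its exterior square factor vanishes there \cite{Sha97}. So $L^\infty(2s,\tau,\rho)$ has at most a simple pole at $\frac12$. Since $L^\infty(s,\tau\times\Theta)$ is holomorphic at $\frac12$, it cannot vanish there. Archimedean $L$-factors have no zeros, and taking the product over $i$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-central}}\label{subsection-proof-central}
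(1) Let $\LL$ be the genus of $E_8^k$ and let $N=2$. An orthogonal summand of a unimodular lattice is unimodular, so \eqref{eq-hyp} holds. Put
\[
\lambda_i=v_i-n+i-\tfrac12,\qquad\mu_i=w_i-n+i.
\]
Then \eqref{eq-interlacing} reads $\lambda_1\ge\mu_1\ge\dots\ge\lambda_n\ge\mu_n>0$. Let $U$ be the irreducible representation of $\SO(V)(\R)$ with highest weight $\lambda$, extended to $G(\R)$ by letting $-1_V$ act trivially. By the classical branching law, $U$ contains the irreducible representation $U_\mu$ of $\SO(W)(\R)$ with highest weight $\mu$.

Fix $\delta\in\Or(W)(\Q)$ of determinant $-1$. By Theorem~\ref{thm-arthur}(iii), after conjugating by $\delta$ if necessary, there is an eigenform $g_0\in M(\SO(W),U_\mu)$ with $\psi(g_0)=\Sigma$. The central element $-1_W\in\SO(W)(\Q)$ fixes every lattice, so it acts trivially on $U_\mu$. The reflection in $e$ is the product of $-1_V$ and $-1_W$, so it also acts trivially on $U_\mu$. Therefore
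\[
g_\Sigma(L)=g_0(L)+\delta^{-1}g_0(\delta L)
\]
belongs to $M(H,U)$. Since $\mu_n\neq0$, the representations $U_\mu$ and $\delta^{-1}U_\mu$ of $\SO(W)(\R)$ are inequivalent. Thus $g_\Sigma$ is non-zero, and it is an eigenform with parameter $\Sigma$.

For fixed $(v_i)$, the forms $g_\Sigma$ have distinct systems of eigenvalues. After scaling, they are part of an orthonormal eigenbasis $\BB_H$. Theorem~\ref{thm-orthogonality} gives pairwise orthogonal eigenforms $f_\Sigma\in M(G,U)$ with $\PP(f_\Sigma,g_\Sigma)\ne0$. Put $\Pi=\psi(f_\Sigma)$. By Lemma~\ref{lemma-adelic}, Proposition~\ref{prop-period-L} and Theorem~\ref{thm-arthur}(ii), $\Pi$ is symplectic of level one with weights $v_i$, and $L(\frac12,\Pi\times\Sigma)\ne0$. The parameters $\psi(f_\Sigma)$ are distinct by Theorem~\ref{thm-arthur}(iv).

(2) Let $\Lambda_0=E_8^k$, let $V=\Lambda_0\otimes\Q$, let $e\in\Lambda_0$ be a root, and put $W=e^\perp$. Then $\Lambda_0\cap W\cong E_7\oplus E_8^{k-1}$, and $\Lambda_0$ is the only even unimodular lattice containing $(\Lambda_0\cap W)\oplus\Z e$. So $\Lambda_0$ and $\Lambda_0\cap W$ have the same stabilizer in $\SO(W)(\A_f)$. The forms on $\LL_{\SO(W)}$ are thus the level one forms on $\SO_{8k-1}$.

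Put $\lambda_i=w_i-n+i$ and $\mu_i=v_i-n+i+\frac12$. Let $U$ be the irreducible representation of $\SO(V)(\R)$ with highest weight $\lambda$. By the interlacing hypothesis it contains the representation $U_\mu$ of $\SO(W)(\R)$. Theorem~\ref{thm-arthur}(iii) gives an eigenform $g\in M(\SO(W),U_\mu)$ with $\psi(g)=\Pi$.

By Proposition~\ref{prop-vector} with $N=2$, the form $g$ is the restriction of $A\circ f$ for some $f\in M(\SO(V),U\otimes\Pol_4)$. Decompose $U\otimes\Pol_4$ into irreducible representations, and decompose $f$ accordingly into eigenforms. For one of these, say $f'\in M(\SO(V),U')$, the restriction of $A\circ f'$ is not orthogonal to $g$. Put $\Sigma=\psi(f')$. By Lemma~\ref{lemma-adelic}, Proposition~\ref{prop-period-L} and Theorem~\ref{thm-arthur}(ii), $\Sigma$ is orthogonal of level one and $L(\frac12,\Pi\times\Sigma)\ne0$.

The highest weight $\lambda'$ of $U'$ is the sum of $\lambda$ and a weight of $\Pol_4$. Hence $\sum_i|w'_i-w_i|\le\sum_i|\lambda'_i-\lambda_i|\le4$. \qed

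\subsection{Congruent pairs}

\begin{corollary}\label{cor-congruent}
Let $g$ be an eigenform of trivial weight on the even unimodular lattices of rank $8k$. There is an eigenform $f$ of trivial weight on the genus of $E_8^k\oplus A_1$ such that $\PP(f,g)\neq0$ and
\[
P_p(f,X)\equiv P_p(g,X)\pmod\varpi\qquad\text{for all odd primes }p.
\]
If $\psi(g)$ is cuspidal, then $\psi(f)$ is symplectic of level one and $L(\frac12,\psi(f)\times\psi(g))\ne0$.
\end{corollary}

\begin{proof}
Both groups have rank $4k$, so the first assertion follows from Theorem~\ref{thm-mod2}(1) and Lemma~\ref{lemma-satake}. The second follows from Lemma~\ref{lemma-adelic}, Proposition~\ref{prop-period-L} and Theorem~\ref{thm-arthur}(ii).
\end{proof}

\end{document}
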